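\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\ad}{ad}

\title{On the relaxation time of quantum mean-field systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

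\begin{document}
\maketitle

\begin{abstract}
We prove that a quantum gas of $N$ particles with a smooth mean-field interaction stays close to any energy--Casimir stable state of the Hartree equation up to time $N^{1-\eps}$, where $\eps>0$ is arbitrary. Up to $\eps$, this is the time at which kinetic theory expects collisions to act. The result holds for kinetic energies with bounded velocity, such as the relativistic one. For the Laplacian we reach time $N^{2/3-\eps}$. Planck's constant may be any negative power of $N$, which includes the fermionic scaling $\hbar\sim N^{-1/d}$, and the states may be inhomogeneous and far from thermal equilibrium. The proof approximates the exact propagator by a superposition of evolutions of independent particles with total weight $e^{o(N)}$. It also shows, without any stability assumption, that no convex Lipschitz Casimir can increase on these time scales.
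\end{abstract}

\section{Introduction}

We study how long a quantum gas with a weak long-range interaction can stay away from thermal equilibrium. The particles move on the torus $\T^d=(\R/2\pi\Z)^d$, $d\ge1$. The one-particle space is $\mathfrak h=L^2(\T^d)$ and the momentum is $p=-\ii\hbar\nabla$. On $\mathfrak h^{\otimes n}$ the Hamiltonian is
\begin{equation}\label{H}
H=K+V,\qquad K=\sum_{j=1}^n\omega(p_j),\qquad
V=\sum_{j=1}^nU(x_j)+\frac1N\sum_{i<j}W(x_i-x_j).
\end{equation}
Here $U,W\in C^\infty(\T^d)$ are real, $W$ is even, and $N$ is the expected number of particles. We fix an arbitrary $\kappa>0$ and assume
\[
N^{-\kappa}\le\hbar\le1 .
\]
This contains the scaling $\hbar\sim N^{-1/d}$ of a degenerate Fermi gas, as well as nearly classical gases with much smaller $\hbar$.

\begin{definition}\label{def:kin}
We consider two kinds of kinetic energy and attach an exponent $\theta$ to each.
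\begin{itemize}
\item[(R)] $\omega:\R^d\to[0,\infty)$ is smooth and its derivatives of every order $\ge1$ are bounded. The main example is $\omega(p)=\sqrt{1+|p|^2}$. We set $\theta=1$.
\item[(S)] $\omega(p)=|p|^2/2$. We set $\theta=3/2$.
\end{itemize}
\end{definition}

The effective equation for the one-particle density matrix $\gamma$, with spatial density $\varrho_\gamma$ and $\tr\gamma=N$, is the Hartree equation
\begin{equation}\label{Hartree}
\ii\hbar\,\partial_t\gamma=[h_\gamma,\gamma],\qquad
h_\gamma=\omega(p)+U+\frac1N\,W*\varrho_\gamma .
\end{equation}
It conserves every Casimir $\tr\beta(\gamma)$. For this reason it has a large family of stable stationary states, most of which are not thermal. The many-body dynamics has no such conservation laws. Kinetic theory predicts that these states are quasi-stationary: they should change only through a collision term of size $1/N$, and so survive for all times $t\ll N$ \cite{Lenard,Balescu,CDR}. Our aim is to derive this lower bound on the relaxation time from the Schr\"odinger equation.

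\subsection{Previous results}

The mean-field limit for fermions in the semiclassical scaling goes back to Narnhofer and Sewell \cite{NS} and Spohn \cite{Spohn}. Elgart, Erd\H os, Schlein and Yau \cite{EESY} compared the dynamics with \eqref{Hartree} for short times. Benedikter, Porta and Schlein treated arbitrary fixed times, both for the Laplacian \cite{BPS} and for the relativistic kinetic energy \cite{BPSrel}. Mixed quasi-free states are treated in \cite{BJPSS}. For factorized states, Golse, Mouhot and Paul \cite{GMP} obtained estimates that survive the classical limit. The errors in these works grow exponentially or doubly exponentially in time, so they reach at most $t\sim\log N$. In the classical setting, instabilities show that this restriction cannot be removed for general data \cite{HKN}.

The stability of the effective equation is classical. The rearrangement argument is due to Gardner \cite{Gardner}, and Markowich, Rein and Wolansky \cite{MRW} developed the energy--Casimir method for density matrices. For the many-body system, conservation of energy and entropy gives a corresponding argument only near ground states and thermal states.

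Polynomial times have been reached for classical particles. Caglioti and Rousset \cite{CR} proved the persistence of a class of stable states up to a small power of $N$. Duerinckx and Saint-Raymond \cite{DSR} and Duerinckx \cite{Duerinckx} identified the Lenard--Balescu correction, also on times given by a small power of $N$. Bodineau and Le Bris \cite{BLB} reach the collisional time for a tagged particle in a gas whose own particles do not interact.

In this paper we obtain the predicted exponent in case (R), for the fully interacting system. To our knowledge no earlier result comes close to the collisional time for non-thermal states of \eqref{H} in the semiclassical regime. In case (S) we fall short of the prediction and obtain the exponent $2/3$. We do not prove that relaxation actually occurs at time $N$, and we treat neither singular potentials nor the classical case $\hbar=0$.

\subsection{States of the many-body and of the effective system}

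We work on the Fock space $\bigoplus_{n\ge0}\mathfrak h^{\otimes n}$, which contains the fermionic Fock space as an invariant subspace. The number operator is $\cN$. On $\mathfrak h^{\otimes n}$ we put $\dG(b)=\sum_jb_j$ and $\Gamma(u)=u^{\otimes n}$. We write $\tr$ for the trace on $\mathfrak h$ and $\Tr$ for the trace on Fock space. The trace and Hilbert--Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$.

A state $\rho_0$ evolves into $\rho_t=e^{-\ii tH/\hbar}\rho_0\,e^{\ii tH/\hbar}$. Its one-particle density matrix $\gamma_t$ is defined by $\tr(b\gamma_t)=\Tr(\dG(b)\rho_t)$. From now on $\gamma_t$ always refers to this exact evolution.

\begin{definition}\label{def:adm}
A state $\rho_0$ is \emph{admissible} if it commutes with $\cN$, if $\tr\gamma_0=N$, and if
\begin{equation}\label{laplace}
\Tr\big(\rho_0\,e^{\dG(b)}\big)\le\exp\tr\big(\gamma_0(e^b-1)\big)
\end{equation}
for every bounded self-adjoint $b$. We also require
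\begin{equation}\label{moments0}
\tr\big(\omega(p)^q\gamma_0\big)\le C_qN
\end{equation}
for $q=1$ in case (R), and for every $q\in\mathbb N$ in case (S).
\end{definition}

Both standard kinds of uncorrelated data satisfy \eqref{laplace}. For the gauge-invariant fermionic quasi-free state with $0\le\gamma_0\le1$, the left side is $\det(1+\gamma_0^{1/2}(e^b-1)\gamma_0^{1/2})$. For $\rho_0=(\gamma_0/N)^{\otimes N}$ it is $(1+N^{-1}\tr\gamma_0(e^b-1))^N$. In either case we use $1+x\le e^x$.

The Hartree energy and the energy--Casimir functional are
\[
\cE(\gamma)=\tr\big((\omega(p)+U)\gamma\big)
+\frac1{2N}\iint W(x-y)\varrho_\gamma(x)\varrho_\gamma(y)\,dx\,dy,
\qquad
\cF(\gamma)=\cE(\gamma)+\tr\beta(\gamma).
\]

\begin{definition}\label{def:stable}
Let $B>0$. An operator $\gamma_*\ge0$ with trace $N$ and finite kinetic energy is \emph{$B$-stable} if there is a convex $B$-Lipschitz function $\beta:[0,\infty)\to\R$ with $\beta(0)=0$ such that
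\begin{equation}\label{coercive}
\|\gamma-\gamma_*\|_1^2\le BN\big(\cF(\gamma)-\cF(\gamma_*)\big)
\end{equation}
for all $\gamma\ge0$ with $\tr\gamma\le2N$ and finite kinetic energy.
\end{definition}

Both $\gamma_*$ and $\beta$ may depend on $N$ and $\hbar$. This is a static condition on the Hartree functional. Lemma \ref{lem:stable} verifies it for decreasing functions of the one-particle energy.

\section{On the lifetime of stable states}

Fix $0<\eps<1$ and put
\begin{equation}\label{delta}
\delta=\delta_N(t)=\Big(\frac{(1+|t|)^\theta}{N^{1-\eps}}\Big)^{1/2}.
\end{equation}
Constants may depend on $d,\kappa,\eps,\omega,U,W,B$ and the constants in \eqref{moments0}. They never depend on $N$, $\hbar$ or $t$. We write $\Sigma_r(\gamma)$ for the sum of the $r$ largest eigenvalues of $\gamma$.

\begin{theorem}\label{thm:casimir}
There is $N_0$ such that for $N\ge N_0$, every admissible $\rho_0$, every $t\in\R$ and every $r\in\mathbb N$,
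\begin{equation}\label{major}
\Sigma_r(\gamma_t)\le\Sigma_r(\gamma_0)+N\delta_N(t).
\end{equation}
Consequently $\tr\beta(\gamma_t)\le\tr\beta(\gamma_0)+2BN\delta_N(t)$ for every convex $B$-Lipschitz $\beta$ with $\beta(0)=0$.
\end{theorem}

\begin{theorem}\label{thm:main}
There are $N_0$ and $C$ such that for $N\ge N_0$, every $B$-stable $\gamma_*$, every admissible $\rho_0$ and every $t\in\R$,
\begin{equation}\label{main}
\frac1N\|\gamma_t-\gamma_*\|_1
\le C\Big(\frac{\cF(\gamma_0)-\cF(\gamma_*)}{N}+\delta_N(t)\Big)^{1/2}.
\end{equation}
\end{theorem}

In particular, if $\gamma_0=\gamma_*$, then
\[
\frac1N\|\gamma_t-\gamma_*\|_1\le CN^{-\eps/4}
\qquad\text{for}\qquad
|t|\le\begin{cases}
N^{1-2\eps}&\text{in case (R)},\\
N^{\frac23(1-2\eps)}&\text{in case (S)}.
\end{cases}
\]
Both theorems are trivial when $\delta\ge1$. We therefore assume $\delta\le1$, which implies $|t|\le N$, and we always take $N$ large.

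\subsection{Heuristics for the time scale}

Independent particles in a common field evolve by $\Gamma(u)$ for some unitary $u$. Such an evolution does not change the eigenvalues of $\gamma_0$. Moreover, the probability of observing an excess of $N\delta$ particles in a given subspace is at most $e^{-cN\delta^2}$. The same conclusion holds for a superposition $\sum c_\alpha\Gamma(u_\alpha)$ as long as
\[
\log\sum_\alpha|c_\alpha|\ll N\delta^2 .
\]

We build such a superposition for the true propagator. A smooth interaction involves essentially $N^{o(1)}$ Fourier modes of the density. If the velocities are bounded, it is enough to let these modes act $N^{o(1)}$ times per unit time. Each action of one mode is a superposition of common kicks, with polynomial total weight. The logarithm of the weight at time $t$ is thus $tN^{o(1)}$. Since the dynamics is unitary, the errors of all these approximations add up linearly in time, and no Gronwall factor appears. In case (S) we can only show that the velocities stay below about $t^{1/2}$, which explains the exponent $\theta=3/2$.

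Several ingredients are known in other contexts. Writing a propagator as a superposition of one-body evolutions is the auxiliary field method \cite{SK}. The $\ell^1$ weight of such superpositions is used to measure the cost of classical simulation \cite{DK}. Passing exponential tail bounds to superpositions of few terms is familiar from quantum information theory \cite{Renner}. We also use splitting formulas of high order \cite{Yoshida} and their commutator error bounds \cite{CSTWZ}.

\subsection{Preliminary studies}

Write $W=\sum_k\widehat W(k)e^{\ii k\cdot x}$. List the functions $\cos(k\cdot x)$ and $\sin(k\cdot x)$, $k\in\Z^d$, as $a_1,a_2,\dots$ in order of increasing $|k|$. Let $w_l$ be the corresponding coefficient $\widehat W(k)$, and put $A_l=\dG(a_l)$. Then
\begin{equation}\label{modes}
V=\dG\Big(U-\frac{W(0)}{2N}\Big)+\frac1{2N}\sum_lw_lA_l^2 .
\end{equation}
We shall restrict the particle number by means of
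\[
\Omega=\one(\cN\le2N)\,\rho_0^{1/2}.
\]
This operator is self-adjoint and $\Omega^2\le\rho_0$. We begin with the law of large numbers for the initial state.

\begin{lemma}\label{lem:lln}
Let $\rho_0$ be admissible, let $b$ be self-adjoint with $\|b\|\le1$, and let $0\le s\le2$. Then
\begin{gather}
\Tr\big[\rho_0\,\one\big(\dG(b)\ge\tr(b\gamma_0)+Ns\big)\big]\le e^{-Ns^2/4},\label{tail}\\
\Var_{\rho_0}\dG(b)\le N,\qquad
\Tr\big[\rho_0\,\cN^2\,\one(\cN>2N)\big]\le4N^2e^{-N/4}.\label{var}
\end{gather}
\end{lemma}

\begin{proof}
For $0\le\lambda\le1$ we have $e^{\lambda b}-1\le\lambda b+\lambda^2$. Hence \eqref{laplace} gives
\[
\Tr\big(\rho_0e^{\lambda\dG(b)}\big)\le\exp\big(\lambda\tr(b\gamma_0)+\lambda^2N\big).
\]
Markov's inequality with $\lambda=s/2$ proves \eqref{tail}. Next apply \eqref{laplace} to $\lambda b$ and take logarithms. The two sides agree to first order at $\lambda=0$. Comparing second derivatives bounds the variance by $\tr(b^2\gamma_0)\le N$. Finally, $x^2\le4N^2e^{(x-2N)/2}$ for $x\ge2N\ge4$, and $\Tr(\rho_0e^{\cN/2})\le e^{3N/4}$.
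\end{proof}

The next lemma provides stable states. It is a version of the energy--Casimir argument of \cite{MRW}, with constants uniform in $N$ and $\hbar$.

\begin{lemma}\label{lem:stable}
Assume $\omega(p)\to\infty$ as $|p|\to\infty$. Let $F:\R\to[0,\infty)$ be nonincreasing and $\Lambda$-Lipschitz, with $F=0$ on $[e_0,\infty)$. Suppose that
\[
\gamma_*=N\hbar^dF(h_{\gamma_*}),\qquad\tr\gamma_*=N .
\]
There are $w_*,B>0$, depending only on $d,\omega,\Lambda,e_0$ and an upper bound for $\|U\|_\infty+\|W\|_\infty$, such that $\gamma_*$ is $B$-stable whenever $\sum_k\max(0,-\widehat W(k))\le w_*$. Moreover, $\gamma_*$ satisfies \eqref{moments0}.
\end{lemma}

No smallness is needed if $\widehat W\ge0$. For $U=0$, explicit examples are the operators $N\hbar^dF_0(\omega(p))$, where $F_0$ is any profile of this kind, normalized to give trace $N$. They define fermionic states when $N\hbar^dF_0(\inf\omega)\le1$.

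\begin{proof}
Put $h=h_{\gamma_*}$, $\nu=N\hbar^d$, $G=\nu F$ and $e_-=-\|U\|_\infty-\|W\|_\infty$. Then $h\ge\omega(p)+e_-$, and $e_0>e_-$ because $\gamma_*\ne0$. With $\bar g=G(e_-)$, define
\[
\beta(s)=\int_{e_-}^{e_0}(s-G(z))_+\,dz+(s-\bar g)_+-e_0s .
\]
This function is convex, vanishes at $0$, and has a bounded Lipschitz constant. Since $G$ is nonincreasing, we find for $s\ge0$ and $e\ge e_-$ that
\begin{align*}
R(s,e)&:=\beta(s)-\beta(G(e))+e\,(s-G(e))\\
&\phantom{:}=\int_{e_-}^e(s-G(z))_+\,dz+\int_e^\infty(G(z)-s)_+\,dz+(s-\bar g)_+ .
\end{align*}
The function $G$ is $\nu\Lambda$-Lipschitz and takes every value in $[0,\bar g]$ on $[e_-,e_0]$. Therefore
\begin{equation}\label{Rlower}
R(s,e)\ge\max\Big\{\frac{(\min(s,\bar g)-G(e))^2}{2\nu\Lambda},\ (s-\bar g)_+,\ s\,\one(e>e_0+1)\Big\}.
\end{equation}

Let $\gamma$ be as in Definition \ref{def:stable}. Take orthonormal eigenbases $(\varphi_j)$ of $\gamma$ and $(\psi_l)$ of $h$, with eigenvalues $\lambda_j$ and $z_l$. As in the proof of Klein's inequality,
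\[
\cD:=\tr\big[\beta(\gamma)-\beta(\gamma_*)+h(\gamma-\gamma_*)\big]
=\sum_{j,l}R(\lambda_j,z_l)\,|\langle\varphi_j,\psi_l\rangle|^2 .
\]
Put $\gamma'=\min(\gamma,\bar g)$ and $P=\one(h\le e_0+1)$. Then \eqref{Rlower} gives
\[
\|\gamma'-\gamma_*\|_2^2\le2\nu\Lambda\cD,\qquad
\|\gamma-\gamma'\|_1\le\cD,\qquad
\tr(P^\perp\gamma')\le\cD .
\]
By the min--max principle, $P$ has rank at most $C\hbar^{-d}$. We decompose
\[
\gamma'-\gamma_*=P(\gamma'-\gamma_*)+P^\perp(\gamma'-\gamma_*)P+P^\perp\gamma'P^\perp
\]
and apply Cauchy--Schwarz to the first two terms. This yields $\|\gamma-\gamma_*\|_1\le C\sqrt{N\cD}+2\cD$. The left side is also at most $3N$, so $\|\gamma-\gamma_*\|_1^2\le C_0N\cD$. Finally,
\[
\cF(\gamma)-\cF(\gamma_*)
=\cD+\frac1{2N}\sum_k\widehat W(k)\big|\tr\big(e^{\ii k\cdot x}(\gamma-\gamma_*)\big)\big|^2
\ge\Big(\frac1{C_0}-\frac{w_*}2\Big)\frac{\|\gamma-\gamma_*\|_1^2}N .
\]
We take $w_*=1/C_0$ and $B$ sufficiently large.

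The range of $\gamma_*$ lies in that of $P$, which gives \eqref{moments0} for $q=1$. In case (S), the potential in $h$ is bounded in every $C^m$. The elliptic estimate $\|\omega(p)^q\psi\|\le C_q(\|h^q\psi\|+\|\psi\|)$ then holds uniformly in $\hbar\le1$ and gives the other moments.
\end{proof}

We turn to the dynamics on a sector with $n\le2N$ particles. Expanding $U$ and $W$ in Fourier series, we write $V=\sum_\mu v_\mu e^{\ii\mathbf l_\mu\cdot x}$ with $\mathbf l_\mu\in\Z^{dn}$. Each term involves one or two particles. For every particle $j$ and every $m$,
\begin{equation}\label{fourierV}
\sum_{\mu\text{ involves }j}\langle\mathbf l_\mu\rangle^m|v_\mu|\le C_m,
\qquad
\sum_\mu\langle\mathbf l_\mu\rangle^m|v_\mu|\le C_mN,
\end{equation}
where $\langle\mathbf l\rangle=1+|\mathbf l|$. These bounds remain true if some Fourier modes of $W$ are deleted.

\begin{lemma}\label{lem:comm}
Let $n\le2N$ and $v\ge1$. Let $K'=\sum_j\omega'(p_j)$, where $|\partial^\alpha\omega'|\le C_\alpha v$ for all $|\alpha|\ge1$, and let $V'$ satisfy \eqref{fourierV}. Put $X=-\ii K'/\hbar$ and $Y=-\ii V'/\hbar$. Then for $r\ge1$ and $Z_0,\dots,Z_r\in\{X,Y\}$,
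\[
\|\ad_{Z_r}\cdots\ad_{Z_1}Z_0\|\le C_r\,\hbar^{-1}Nv^r .
\]
\end{lemma}

\begin{proof}
Consider operators given together with a representation $O=\sum_\sigma e^{\ii\mathbf k_\sigma\cdot x}g_\sigma(p)$, in which each term involves at most $r+2$ particles. Put
\[
[O]_m=\sum_\sigma\langle\mathbf k_\sigma\rangle^m\|g_\sigma\|_{C^m}.
\]
Then $\|O\|\le[O]_0$ and $[V']_m\le C_mN$. From $g(p)e^{\ii\mathbf k\cdot x}=e^{\ii\mathbf k\cdot x}g(p+\hbar\mathbf k)$ we obtain
\begin{align*}
\hbar^{-1}\big[K',e^{\ii\mathbf k\cdot x}g(p)\big]
&=e^{\ii\mathbf k\cdot x}g(p)\sum_j\int_0^1k_j\cdot\nabla\omega'(p_j+s\hbar k_j)\,ds,\\
\hbar^{-1}\big[e^{\ii\mathbf l\cdot x},e^{\ii\mathbf k\cdot x}g(p)\big]
&=-e^{\ii(\mathbf k+\mathbf l)\cdot x}\int_0^1\mathbf l\cdot\nabla g(p+s\hbar\mathbf l)\,ds .
\end{align*}
The first commutator involves no new particle. The second vanishes unless the two terms share a particle, and then it involves at most one new particle. Using the first bound in \eqref{fourierV}, we get
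\[
\big[\hbar^{-1}\ad_{K'}O\big]_m\le C_{m,r}\,v\,[O]_{m+1},
\qquad
\big[\hbar^{-1}\ad_{V'}O\big]_m\le C_{m,r}\,[O]_{m+1}.
\]
In a nonzero nested commutator we may assume $Z_0=Y$, up to a sign. Applying these bounds $r$ times proves the claim.
\end{proof}

We use the following result of Yoshida \cite{Yoshida}. For every $r$ there are $J$ and real numbers $s_1,\dots,s_{2J}$ such that
\begin{equation}\label{splitting}
S(\tau)=e^{s_1\tau X}e^{s_2\tau Y}\cdots e^{s_{2J-1}\tau X}e^{s_{2J}\tau Y}
\end{equation}
agrees with $e^{\tau(X+Y)}$ through order $\tau^r$, as a formal power series in noncommuting variables. The next lemma is the commutator bound of \cite{CSTWZ}. We include the argument because $X$ may be unbounded.

\begin{lemma}\label{lem:split}
In the setting of Lemma \ref{lem:comm}, with $\omega'$ and $V'$ real,
\[
\|S(\tau)-e^{\tau(X+Y)}\|\le C_r\,\hbar^{-1}Nv^r|\tau|^{r+1}.
\]
\end{lemma}

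\begin{proof}
We compute on $C^\infty(\T^{dn})$, which is invariant under $X$, $Y$ and their exponentials. Write $S(\tau)=e^{\tau Z_1}\cdots e^{\tau Z_{2J}}$. Then $S'(\tau)=Q(\tau)S(\tau)$ with
\[
Q(\tau)=\sum_je^{\tau\ad_{Z_1}}\cdots e^{\tau\ad_{Z_{j-1}}}Z_j .
\]
Conjugation by $e^{\tau Z}$ preserves the operator norm. Taylor's formula therefore gives
\[
\Big\|e^{\tau\ad_Z}O-\sum_{l<q}\frac{\tau^l}{l!}\ad_Z^lO\Big\|\le|\tau|^q\,\|\ad_Z^qO\| .
\]
Expand the conjugations in $Q(\tau)$ from the innermost one outwards. Keep the terms of total degree less than $r$ in $\tau$, and do not expand the remainders further. Each remainder is bounded by $C|\tau|^r$ times the norm of a commutator from Lemma \ref{lem:comm}. The terms kept form the Taylor polynomial of the formal series $S'S^{-1}$, which equals $X+Y$ by the order condition. Thus $\|Q(\tau)-X-Y\|\le C_r\hbar^{-1}Nv^r|\tau|^r$. Integrating the derivative of $e^{-\tau(X+Y)}S(\tau)$ finishes the proof.
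\end{proof}

In case (S) we also need to control fast particles. Put $P_j=1+|p_j|^2/2$ and
\[
\langle O\rangle_t=\Tr\big(O\,e^{-\ii tH/\hbar}\Omega^2e^{\ii tH/\hbar}\big),
\qquad
m_q(t)=\frac1N\Big\langle\sum_jP_j^q\Big\rangle_t .
\]

\begin{lemma}\label{lem:moments}
In case (S), $m_q(t)\le C_q(1+|t|)^q$ for every integer $q\ge2$.
\end{lemma}

\begin{proof}
By \eqref{moments0}, $\Omega^2$ is a mixture of smooth vectors in sectors with $n\le2N$. The evolution preserves smoothness.

We first bound the mean kinetic energy. Put $D=1+K/N$. Since $D(p+\hbar\mathbf l)\le C\langle\mathbf l\rangle^2D(p)$, the bounds \eqref{fourierV} give $\|D^s(V/N)D^{-s}\|\le C_s$ for $s\ge0$. Expanding the power of $1+H/N=D+V/N$, we obtain
\[
\big\|\big((1+H/N)^q-D^q\big)\psi\big\|\le C\|D^{q-1}\psi\|\le\tfrac12\|D^q\psi\|+C\|\psi\| .
\]
Conservation of $H$, Jensen's inequality and \eqref{moments0} now give
\begin{equation}\label{Dbound}
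\langle D^{2q}\rangle_t\le C\langle D^{2q}\rangle_0\le C\big(1+m_{2q}(0)\big)\le C .
\end{equation}

Next let $V_j=U(x_j)+N^{-1}\sum_{i\ne j}W(x_j-x_i)$. Say that an operator has order $m$ if it equals $\sum_{|\alpha|\le m}f_\alpha(x)p_j^\alpha$, where the $f_\alpha$ and their $x_j$-derivatives are bounded uniformly in $N$ and $\hbar$. If $O$ has order $2q-2$, integration by parts gives
\begin{equation}\label{order}
|\langle\varphi,O\psi\rangle|\le C\|P_j^{(q-1)/2}\varphi\|\,\|P_j^{(q-1)/2}\psi\| .
\end{equation}
We add to $P_j^q$ the first correction coming from the potential energy of particle $j$. This gives
\[
\frac\ii\hbar\big[H,P_j^q+qP_j^{q-1}V_j\big]
=\frac\ii\hbar[V_j,P_j^q]+q\frac\ii\hbar[V_j,P_j^{q-1}]V_j
+qP_j^{q-1}\sum_i\Big(\nabla_iV_j\cdot p_i-\frac{\ii\hbar}2\Delta_iV_j\Big).
\]
The leading part of the first term is $-q\nabla_jV_j\cdot p_jP_j^{q-1}$. It cancels the leading part of the summand $i=j$. For $i\ne j$ the derivatives $\nabla_iV_j$ and $\Delta_iV_j$ carry a factor $1/N$. Hence the right side has the form $O_0+N^{-1}\sum_{i\ne j}O_i\cdot p_i$, with all $O_i$ of order $2q-2$. By \eqref{order} and $N^{-1}\sum_iP_i\le2D$, its expectation is bounded in absolute value by that of $CP_j^{q-1}D$. The same is true of the correction $P_j^{q-1}V_j$.

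Put $\bar m=\sup_{|s|\le|t|}m_q(s)$, which is finite by \eqref{Dbound}. Integrate in time and sum over $j$. The operators $P_j$ and $D$ commute, so H\"older's inequality and \eqref{Dbound} yield
\[
\bar m\le C+C(1+|t|)\,\bar m^{1-1/q}.
\]
This proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:casimir}}

The main step is the following comparison with independent particles.

\begin{proposition}\label{prop:sup}
For $|t|\le N$ there are countably many numbers $c_\alpha\in\mathbb C$ and unitaries $u_\alpha$ on $\mathfrak h$ such that
\begin{equation}\label{superposition}
\Big\|e^{-\ii tH/\hbar}\Omega-\sum_\alpha c_\alpha\Gamma(u_\alpha)\Omega\Big\|_2\le\frac1N,
\qquad
\sum_\alpha|c_\alpha|\le\exp\big(N^{\eps/2}(1+|t|)^\theta\big).
\end{equation}
\end{proposition}

We prove it in the next two subsections, with all operators restricted to $\cN\le2N$. Put $\eta=\eps/(4d+8)$.

In case (R) let $v=1$ and $\omega'=\omega$. In case (S) let
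\[
v=N^\eta(1+|t|)^{1/2},\qquad\omega'(p)=\tfrac12|p|^2\zeta(p/v),
\]
where $\zeta\in C_c^\infty(\R^d;[0,1])$ equals $1$ on the unit ball. In both cases $|\partial^\alpha\omega'|\le C_\alpha v$ for $|\alpha|\ge1$.

Let $W'$ be the part of $W$ with modes $|k|\le N^\eta$. These modes correspond to the functions $a_1,\dots,a_M$, with $M\le CN^{d\eta}$. Define $K'$ and $V'$ by \eqref{H} with $\omega'$ and $W'$, and put
\[
L=\big\lceil N^\eta v(1+|t|)\big\rceil\le2N^{2\eta}(1+|t|)^\theta,\qquad\tau=t/L .
\]
Let $S(\tau)$ be the product \eqref{splitting} for $K'$ and $V'$. Its order $r$ is chosen below. By the triangle inequality,
\begin{align}
\big\|e^{-\ii tH/\hbar}\Omega-S(\tau)^L\Omega\big\|_2
\le{}&\big\|\big(e^{-\ii t(K+V)/\hbar}-e^{-\ii t(K'+V)/\hbar}\big)\Omega\big\|_2\label{T1}\\
&+\big\|e^{-\ii t(K'+V)/\hbar}-e^{-\ii t(K'+V')/\hbar}\big\|\label{T2}\\
&+\big\|e^{-\ii t(K'+V')/\hbar}-S(\tau)^L\big\|.\label{T3}
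\end{align}

\subsection{Controlling the errors}

\subsubsection{Estimate of Term \eqref{T1}}

This term vanishes in case (R). In case (S), $\omega-\omega'$ is supported in $|p|\ge v$, so
\[
(\omega-\omega')(p_j)^2\le(2/v^2)^{q-2}P_j^q .
\]
Cauchy--Schwarz and Lemma \ref{lem:moments} give, for $|s|\le|t|\le N$,
\[
\big\|(K-K')e^{-\ii sH/\hbar}\Omega\big\|_2^2
\le2N^2(2/v^2)^{q-2}m_q(s)\le C_qN^{4-2\eta(q-2)} .
\]
By Duhamel's formula, Term \eqref{T1} is at most $C_qN^{3+\kappa-\eta(q-2)}$. This is less than $N^{-2}$ for a sufficiently large fixed $q$.

\subsubsection{Estimate of Term \eqref{T2}}

Since $W$ is smooth, $\|V-V'\|\le2N\|W-W'\|_\infty\le C_mN^{1-m\eta}$ for every $m$. Duhamel's formula bounds Term \eqref{T2} by $C_mN^{2+\kappa-m\eta}$. This is less than $N^{-2}$ for a large fixed $m$.

\subsubsection{Estimate of Term \eqref{T3}}

All factors are unitary, so the errors of the $L$ steps add up. We have $v|\tau|\le N^{-\eta}$. By Lemma \ref{lem:split}, Term \eqref{T3} is at most
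\[
C_r\hbar^{-1}N|t|\,(v|\tau|)^r\le C_rN^{2+\kappa-r\eta}.
\]
We fix $r$ so that this is less than $N^{-2}$. Then $J$ and the numbers $s_j$ in \eqref{splitting} do not depend on $N$.

\subsection{Controlling the weight of the superposition}

The kinetic factors of $S(\tau)$ already have the form $\Gamma(u)$. By \eqref{modes}, each potential factor is the product of one operator of this form and $M$ operators
\[
e^{-\ii\lambda(A_l/N)^2},\qquad
|\lambda|=\frac{|s_j\tau w_l|N}{2\hbar}\le CN^{1+\kappa}.
\]
The spectrum of $A_l/N$ lies in $[-2,2]$. Fix $\zeta_0\in C_c^\infty((-\pi,\pi))$ with $\zeta_0=1$ on $[-2,2]$, and expand
\[
\zeta_0(y)e^{-\ii\lambda y^2}=\sum_{m\in\Z}\hat c_me^{\ii my},\qquad|y|\le\pi .
\]
The $H^1$ norm of the left side is at most $C(1+|\lambda|)$. By Cauchy--Schwarz the same is true of $\sum_m|\hat c_m|$. Therefore
\[
e^{-\ii\lambda(A_l/N)^2}=\sum_m\hat c_m\,\Gamma\big(e^{\ii ma_l/N}\big),
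\qquad\sum_m|\hat c_m|\le CN^{1+\kappa}.
\]
The coefficients do not depend on the particle number. There are $JLM$ such factors in $S(\tau)^L$, and $\Gamma(u)\Gamma(u')=\Gamma(uu')$. Multiplying out gives $S(\tau)^L=\sum_\alpha c_\alpha\Gamma(u_\alpha)$ with
\[
\log\sum_\alpha|c_\alpha|\le CLM\log N\le CN^{(d+2)\eta}(1+|t|)^\theta\log N .
\]
Since $(d+2)\eta=\eps/4$, Proposition \ref{prop:sup} follows.\qed

\subsection{Conclusion}

For an orthogonal projection $b$ on $\mathfrak h$ of finite rank $r$, put
\[
\Pi_b=\one\big(\dG(b)>\Sigma_r(\gamma_0)+N\delta/2\big),
\]
with the convention $\Sigma_0=0$. For any unitary $u$ we have $\Gamma(u)^*\dG(b)\Gamma(u)=\dG(u^*bu)$. Ky Fan's principle gives $\tr(u^*bu\,\gamma_0)\le\Sigma_r(\gamma_0)$. Hence \eqref{tail} and $\Omega^2\le\rho_0$ imply
\begin{equation}\label{oneterm}
\|\Pi_b\Gamma(u)\Omega\|_2\le e^{-N\delta^2/32}.
\end{equation}
Recall that $N\delta^2=N^\eps(1+|t|)^\theta$. This dominates the logarithm of the weight in \eqref{superposition}, so
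\[
\|\Pi_be^{-\ii tH/\hbar}\Omega\|_2\le\frac1N+e^{-N\delta^2/32}\sum_\alpha|c_\alpha|\le\frac2N .
\]
Since $0\le\dG(b)\le\cN$, we conclude with \eqref{var} that
\[
\tr(b\gamma_t)\le\Sigma_r(\gamma_0)+\frac{N\delta}2+2N\Big(\frac2N\Big)^2+4N^2e^{-N/4}
\le\Sigma_r(\gamma_0)+N\delta .
\]
Maximizing over $b$ proves \eqref{major}.

For $s>0$ we have
\begin{equation}\label{level}
\tr(\gamma-s)_+=\max_{r\ge0}\big(\Sigma_r(\gamma)-sr\big).
\end{equation}
Thus \eqref{major} gives $\tr(\gamma_t-s)_+\le\tr(\gamma_0-s)_++N\delta$. A convex $B$-Lipschitz function with $\beta(0)=0$ has the representation
\begin{equation}\label{betarep}
\beta(x)=\beta'(0+)\,x+\int_{(0,\infty)}(x-s)_+\,d\beta'(s),
\end{equation}
where $d\beta'$ is a nonnegative measure of mass at most $2B$. Since $\tr\gamma_t=N$, the second assertion of Theorem \ref{thm:casimir} follows.\qed

\section{Persistence of stable states}

We now prove Theorem \ref{thm:main}. By \eqref{modes}, a state $\rho$ with one-particle density matrix $\gamma$ has energy
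\begin{equation}\label{energy}
\Tr(H\rho)=\cE(\gamma)+\frac1{2N}\sum_lw_l\Var_\rho(A_l)-\frac{W(0)}{2N}\tr\gamma .
\end{equation}
Suppose first that $\widehat W\ge0$. Then \eqref{energy}, \eqref{var} and conservation of energy give $\cE(\gamma_t)\le\cE(\gamma_0)+C$. Together with Theorem \ref{thm:casimir} and \eqref{coercive}, this proves \eqref{main}.

For general $W$ the variances at time $t$ can enter with the wrong sign. We therefore split the state into parts in which the density is sharply determined.

\subsection{Localization of the density}

Put $\tilde\rho=\|\Omega\|_2^{-2}e^{-\ii tH/\hbar}\Omega^2e^{\ii tH/\hbar}$, and let $\tilde\gamma$ be its one-particle density matrix. We have $H\ge-C\cN(1+\cN/N)$ and $|\cE(\gamma_0)|\le CN$. Hence \eqref{var}, \eqref{energy} and conservation of $H$ and $\cN$ give
\begin{equation}\label{tilde}
\|\tilde\gamma-\gamma_t\|_1\le1,\qquad\Tr(H\tilde\rho)\le\cE(\gamma_0)+C .
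\end{equation}

The operators $A=(A_1,\dots,A_M)$ are commuting multiplication operators. For $y\in\R^M$ define
\[
\chi_y=(2\pi N)^{-M/4}\exp\Big(-\frac{|A-y|^2}{4N}\Big),\qquad
\pi_y=\Tr(\chi_y^2\tilde\rho),\qquad
\rho^y=\frac{\chi_y\tilde\rho\,\chi_y}{\pi_y}.
\]
Since $\int\chi_y^2\,dy=1$, the measure $\pi_y\,dy$ is a probability measure. We denote its expectation by $\E_y$. The one-particle density matrix $\gamma^y$ of $\rho^y$ satisfies $\tr\gamma^y\le2N$.

Averaging over $y$ multiplies the position kernel of $\tilde\rho$ by $\exp(-|A(x)-A(x')|^2/(8N))$. Let $\xi_1,\dots,\xi_M$ be independent centered Gaussian variables of variance $1/(4N)$, and put $\phi=\sum_{l\le M}\xi_la_l$. Then
\begin{equation}\label{gauge}
\E_y\rho^y=\E_\xi\,\Gamma(e^{\ii\phi})\,\tilde\rho\,\Gamma(e^{-\ii\phi}).
\end{equation}
We have $\E_\xi\sum_l|\xi_l|\le MN^{-1/2}$, $MN^{2\eta}\le CN^{\eps/4}$ and $N\delta\ge N^{(1+\eps)/2}$. It follows that
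\begin{equation}\label{mean}
\|\E_y\gamma^y-\gamma_t\|_1\le1+4N\,\E_\xi\|\phi\|_\infty\le N\delta .
\end{equation}

\subsection{Controlling the energy}

The conjugation in \eqref{gauge} does not change the potential energy. In case (R),
\[
\|e^{-\ii\phi}\omega(p)e^{\ii\phi}-\omega(p)\|\le\|[\omega(p),\phi]\|\le C\hbar N^\eta\sum_l|\xi_l| .
\]
In case (S),
\[
\E_\xi\,e^{-\ii\phi}\omega(p)e^{\ii\phi}
=\omega(p)+\frac{\hbar^2}2\,\E_\xi|\nabla\phi|^2\le\omega(p)+MN^{2\eta-1}.
\]
There are at most $2N$ particles, so in both cases $\E_y\Tr(H\rho^y)\le\Tr(H\tilde\rho)+N\delta$. In particular, $\gamma^y$ has finite kinetic energy for almost every $y$.

For $l\le M$,
\[
\E_y\Var_{\rho^y}(A_l)\le\int\Tr\big[(A_l-y_l)^2\chi_y^2\,\tilde\rho\big]\,dy=N .
\]
For $l>M$ the variance is at most $4N^2$, and $\sum_{l>M}|w_l|\le C/N$ by the smoothness of $W$. Using \eqref{energy} and \eqref{tilde}, we obtain
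\begin{equation}\label{energybound}
\E_y\,\cE(\gamma^y)\le\cE(\gamma_0)+CN\delta .
\end{equation}

\subsection{Controlling the Casimirs}

Fix $s>0$ and let $b_y=\one(\gamma^y>s)$. This is a measurable family of projections of finite rank $r_y$. We claim that
\begin{equation}\label{claim}
\int\big\|\Pi_{b_y}\chi_ye^{-\ii tH/\hbar}\Omega\big\|_2^2\,dy\le CN^{-2}.
\end{equation}
Let $Q=[-3N,3N]^M$. Since $|A_l|\le2N$, the Gaussian tail bound shows that the complement of $Q$ contributes at most $2Me^{-N/2}$.

On $Q$ we use Proposition \ref{prop: sup}. The map $\Psi\mapsto(\Pi_{b_y}\chi_y\Psi)_y$ is a contraction from the Hilbert--Schmidt operators to square-integrable families of such operators. The error in \eqref{superposition} therefore contributes at most $1/N$ to the norm in $L^2(Q,dy)$.

Furthermore, the Fourier representation of the Gaussian writes $\chi_y$ as an integral of operators $\Gamma(e^{\ii\sum_l\xi_la_l})$ against a complex measure of total variation at most one. Thus \eqref{oneterm} gives
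\[
\|\Pi_{b_y}\chi_y\Gamma(u_\alpha)\Omega\|_2\le e^{-N\delta^2/32}
\]
for every $y$ and $\alpha$. Altogether the norm in $L^2(Q,dy)$ is at most
\[
\frac1N+(6N)^{M/2}e^{-N\delta^2/32}\sum_\alpha|c_\alpha|\le\frac2N,
\]
where we used $M\log(6N)\le N^{\eps/2}$. This proves \eqref{claim}.

By the definition of $\Pi_{b_y}$,
\[
\tr(\gamma^y-s)_+=\tr(b_y\gamma^y)-sr_y
\le\Sigma_{r_y}(\gamma_0)-sr_y+\frac{N\delta}2+2N\Tr(\Pi_{b_y}\rho^y).
\]
With \eqref{level} and \eqref{claim}, this yields
\[
\E_y\tr(\gamma^y-s)_+\le\tr(\gamma_0-s)_++N\delta ,
\]
uniformly in $s$. We also have $|\E_y\tr\gamma^y-N|\le1$ by \eqref{tilde} and \eqref{gauge}. The representation \eqref{betarep} now gives
\begin{equation}\label{casimirbound}
\E_y\tr\beta(\gamma^y)\le\tr\beta(\gamma_0)+CN\delta .
\end{equation}

\subsection{Conclusion}

Adding \eqref{energybound} and \eqref{casimirbound}, we find $\E_y\cF(\gamma^y)\le\cF(\gamma_0)+CN\delta$. We apply \eqref{coercive} to $\gamma^y$ and use \eqref{mean} and Cauchy--Schwarz:
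\begin{align*}
\|\gamma_t-\gamma_*\|_1
&\le N\delta+\big(\E_y\|\gamma^y-\gamma_*\|_1^2\big)^{1/2}\\
&\le N\delta+\big(BN\,(\cF(\gamma_0)-\cF(\gamma_*)+CN\delta)\big)^{1/2}.
\end{align*}
Since $\delta\le1$ and $\cF(\gamma_0)\ge\cF(\gamma_*)$, this is \eqref{main}, and Theorem \ref{thm:main} is proved.\qed

\end{document}
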